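\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbG}{{\mathbb G}}
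\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\title[Categorical resolutions and alterations]
{Categorical resolutions, alterations and a conjecture of Lunts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lunts conjectured that every separated scheme of finite type over a
field has a categorical resolution by a smooth DG algebra with bounded
cohomology. In characteristic zero Kuznetsov and Lunts deduced this
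from Hironaka's theorem. We prove the conjecture over every perfect
field, with de Jong's alterations in place of resolution of
singularities. The resolving algebra can be chosen in degree zero. If
the field is not algebraic over a finite field, the resolving category
can be chosen to be the derived category of a smooth quasi-projective
variety. Over imperfect fields the conjecture is false.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Categorical resolutions}
Let $X$ be a separated scheme of finite type over a field $k$, and let
$D(X)$ be its derived category of quasi-coherent sheaves. Following
Lunts \cite{Lu1}, a {\it categorical resolution} of $X$ consists of a
smooth DG algebra $A$ and a functor $D(X)\to D(A)$, given by a
bimodule, which is fully faithful on perfect complexes. Smoothness
means that the diagonal bimodule of $A$ is perfect.

If $k$ is perfect, the category $D^b(\coh X)$ is smooth and yields such
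a resolution \cite[Theorem 6.3]{Lu1}. For singular $X$, however, the
corresponding DG algebra has unbounded cohomology, whereas the DG
algebra attached to a scheme is always bounded. (Orlov \cite{Or} makes
boundedness part of the definition of a noncommutative scheme.) In
\cite{Lu2} Lunts asked for a resolution without this defect.

\medskip
\noindent{\bf Conjecture} (Lunts). Every separated scheme of finite
type over a field has a categorical resolution $D(X)\to D(A)$ such that
$H^i(A)=0$ for all but finitely many $i$.
\medskip

He proved it there for Du Bois singularities in characteristic zero, by
means of smooth poset schemes. Kuznetsov and Lunts \cite{KL} then
proved it for all $X$ in characteristic zero, and De Deyn \cite{DD}
gave a second proof. Each of these arguments starts from a usual
resolution of singularities. In characteristic $p$ such resolutions are
known in dimension at most three \cite{CP}. Perry and Schreieder
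\cite{PS} have sketched a proof for $p$ large compared with the
dimension, and the general case is claimed in the preprint \cite{Ti}.
We use none of these results.

\begin{theo}[=Theorem \ref{th-algebra}]\label{intro-algebra}
Let $X$ be a separated scheme of finite type over a perfect field of
any characteristic. Then $X$ has a categorical resolution
$D(X)\to D(A)$ in which $A$ is a smooth algebra concentrated in degree
zero. In particular Lunts' conjecture holds over all perfect fields.
\end{theo}

The assumption on the field is necessary: the conjecture fails over
every imperfect field (Proposition \ref{imperfect}).

\subsection{Alterations and geometric resolutions}
By de Jong's theorem \cite{dJ}, over a perfect field there is a proper
surjection onto $X$ from a smooth scheme. Our main construction turns
any such surjection into a categorical resolution.

\begin{theo}[=Theorem \ref{th-main}]\label{intro-main}
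Let $X$ be as in Theorem \ref{intro-algebra}, and let $\pi:Y\to X$ be a
proper surjective morphism with $Y$ smooth. There is a categorical
resolution $D(X)\to D(A)$ such that

1) $A$ has bounded cohomology;

2) $D(A)$ has a finite semi-orthogonal decomposition in which each
summand is $D(Y)$ or $D(Y\times\bbA^1)$.
\end{theo}

The resolving category can also be made commutative.

\begin{theo}[=Theorems \ref{th-variety}, \ref{th-poset}]\label{intro-geom}
Let $X$ be a separated scheme of finite type over a perfect field $k$.

a) If $k$ is not algebraic over a finite field, there is a categorical
resolution $D(X)\to D(W)$, where $W$ is a smooth quasi-projective
rational variety.

b) If $X$ is proper, there is a categorical resolution $D(X)\to D(\cX)$,
where $\cX$ is a poset scheme $W\hookleftarrow U\hookrightarrow W$ with
$W$ a smooth projective variety and $U\subset W$ an open subset.
\end{theo}

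The functors in all three theorems preserve perfect complexes and are
fully faithful on the whole of $D(X)$. In characteristic zero, the
inverse image along a morphism from a smooth poset scheme can resolve a
reduced $X$ only if $X$ is Du Bois \cite[Theorem 1.3]{Lu2}. Theorem
\ref{intro-geom} shows that this restriction disappears when arbitrary
kernels are allowed.

In one respect we obtain less than \cite{KL}. For proper $X$ the
resolution of \cite{KL} is proper. It also satisfies a coherence
condition on the right adjoint functor, which is part of the definition
used there. The conjecture asks for neither property, and we prove
neither in general. Remark \ref{proper} gives a condition in $K$-theory
under which our method produces a proper resolution.

\subsection{The method}
Put $\cD=D^b(\coh X)$. We first show that $\cD$ is a retract of a
quotient of a category glued from finitely many copies of $\Perf(Y)$.
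Mather \cite{Ma} observed that a finitely dominated space becomes
homotopy finite after multiplication by a circle. In the same way,
$\cD\otimes\Perf(\bbG_m)$ is itself a quotient of such a glued category
$\cC$. This step is modelled on Efimov's theory of the Wall obstruction
for DG categories \cite{Ef2}, with copies of $\Perf(Y)$ in place of
exceptional objects.

The category $\cC$ contains $\Perf(X)\otimes\Lambda$, where $\Lambda$
is generated by the skyscraper sheaf of a point of $\bbG_m$. This sheaf
has an unwanted self-extension, which we remove by gluing $\cC$ to
$\cC^{\op}$. The gluing bimodule need not be perfect. It is, however,
the direct image of a perfect bimodule along an affine line, and this
accounts for the summands $D(Y\times\bbA^1)$.

\subsection{Organization of the paper}
Part 1 contains the proof of Theorem \ref{intro-main}. In Part 2 we
deduce Theorems \ref{intro-algebra} and \ref{intro-geom} and treat
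imperfect fields. The appendix proves the finiteness property of
$D^b(\coh X)$ needed in Section \ref{sec-quotient}. In characteristic
zero this property is due to Efimov \cite{Ef1}, whose proof relies on
\cite{KL}.

\part{Categorical resolutions from alterations}

\section{DG categories and gluing}

The field $k$ is perfect, except in Section \ref{sec-imperfect}.
Schemes are separated and of finite type over $k$. Functors between
derived categories are derived.

\subsection{Conventions}\label{conventions}
By a {\it category} we mean a small pretriangulated idempotent complete
DG category over $k$, and by a {\it functor} a quasi-functor. Thus we
work with DG categories up to Morita equivalence. Colimits and
universal properties are understood in the homotopical sense. Tensor
products and quotients are idempotent completed. The symbol $\Hom$
denotes the complex of morphisms. An {\it embedding} is a fully
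faithful functor. A set of objects {\it generates} a category if it is
contained in no proper thick subcategory.

We write $D(\cC)$ for the derived category of right $\cC$-modules. Its
compact objects form $\cC$. A functor $\cC\to\cC'$ extends to a functor
$D(\cC)\to D(\cC')$ which is continuous (preserves direct sums) and has
a continuous right adjoint. The extension of an embedding is fully
faithful. So an embedding of $\Perf(X)$ into a smooth category with a
generator gives a categorical resolution of $X$.

We use the following standard facts \cite{To,TV,Dr,Ne}.

\smallskip
(F1) Continuous functors $D(\cC)\to D(\cC')$ form the category of
bimodules $D(\cC^{\op}\otimes\cC')$, which contains $\Fun(\cC,\cC')$ as
a full subcategory. For schemes we have $\Perf(Y)^{\op}=\Perf(Y)$ and
$\Perf(Y)\otimes\Perf(Y')=\Perf(Y\times Y')$.

(F2) If $\cC$ is smooth, every functor $\cC\to\cC'$ is a perfect
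bimodule. Smoothness is preserved by tensor products and by passing to
the opposite category. If $Y$ is smooth, so is $\Perf(Y)$.

(F3) Every object of a filtered colimit of categories comes from some
stage, and the $\Hom$ complexes are the colimits of those at the
stages. Tensor product with a category commutes with filtered colimits
and with quotients.

(F4) Let $q:\cC\to\cT$ be the quotient by a set of objects. Then
$\Fun(\cT,\cW)$ is the full subcategory of $\Fun(\cC,\cW)$ consisting
of the functors which kill these objects. The right adjoint of $q$
identifies $D(\cT)$ with their right orthogonal in $D(\cC)$. Morphisms
between objects in the image of $q$ are given by fractions. For every
$K\in\cT$ the object $K\oplus K[1]$ lies in the essential image of $q$.

\subsection{Gluing}
Let $N(u,v)$ be a bimodule, contravariant in $u\in\cC_1$ and covariant
in $v\in\cC_2$. The {\it gluing} $\cC_1\ltimes_N\cC_2$ is the category
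generated by the full subcategories $\cC_1$ and $\cC_2$, with
$$\Hom(u,v)=N(u,v),\qquad \Hom(v,u)=0;$$
see \cite{KL,Or}. Conversely, a category generated by two full
subcategories with $\Hom(\cC_2,\cC_1)=0$ is their gluing along the
$\Hom$ bimodule. Shifting $N$ does not change the gluing. If
$\cC_i'\subset\cC_i$ are full subcategories, their gluing along the
restriction of $N$ embeds in $\cC_1\ltimes_N\cC_2$. If $\cC_1,\cC_2$
are smooth and $N$ is perfect, the gluing is smooth
\cite[Proposition 3.11]{Lu1}.

The {\it cylinder} $\Cyl(F)$ of a functor $F:\cC_1\to\cC_2$ is the
gluing along $N(u,v)=\Hom(Fu,v)$. By (F2) this bimodule is perfect if
$\cC_1$ is smooth. A functor from a gluing to $\cW$ consists of
functors $g_i:\cC_i\to\cW$ and a morphism of bimodules
$N\to\Hom(g_1-,g_2-)$. Hence, by the Yoneda lemma, a functor
$\Cyl(F)\to\cW$ is a triple
\begin{equation}\label{triple}
(g_1,\ g_2,\ g_1\to g_2F).
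\end{equation}

\begin{defi}
A category is {\it glued} if it is obtained from finitely many
categories $\Perf(Y_i)$, with $Y_i$ smooth, by repeated gluing along
perfect bimodules. The schemes $Y_i$ are its {\it components}.
\end{defi}

A glued category is smooth and has a generator. Its $\Hom$ complexes
have bounded cohomology. Indeed, for perfect $N$ the complex $N(u,v)$
lies in the thick subcategory generated by the complexes
$\Hom(u,u')\otimes\Hom(v',v)$, so the claim follows by induction. If
$\cC$ is glued with components $Y_i$, then so is $\cC^{\op}$, and
$\cC\otimes\Perf(\bbA^1)$ is glued with components $Y_i\times\bbA^1$.

\section{Towers}

For the rest of Part 1 we fix a proper surjective morphism $\pi:Y\to X$
with $Y$ smooth, and put
$$\cP=\Perf(Y),\qquad \cD=D^b(\coh X).$$
Such a morphism exists: apply \cite[Theorem 4.1]{dJ} to the reduced
irreducible components of $X$ and take the disjoint union. If $X$ is
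proper, this $Y$ is projective.

\subsection{Generation}
The following lemma is well known.

\begin{lemma}\label{devissage}
The objects $\pi_*y$, $y\in\cP$, generate $\cD$. The exterior product
is an equivalence $\cD\otimes\cD\simeq D^b(\coh(X\times X))$.
\end{lemma}

\begin{proof}
Let $\cT$ be the thick subcategory generated by $\pi_*\cP$. Every
coherent sheaf has a finite filtration whose quotients are ideal
sheaves on integral closed subschemes of its support. By noetherian
induction it is therefore enough to show that $\cO_V\in\cT$ for an
integral closed $V\subset X$, assuming that $\cT$ contains all coherent
sheaves supported on proper closed subsets of $V$.

Choose an integral closed $V'\subset Y$ which maps onto $V$ and is
generically finite over it. The higher direct images of $\cO_{V'}$ have
smaller support, so $F=R^0\pi_*\cO_{V'}$ lies in $\cT$. On a dense open
subset of $V$ we have $F\simeq\cO_V^{\oplus n}$ with $n>0$. Extend the
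graph of this isomorphism to a coherent subsheaf of
$F\oplus\cO_V^{\oplus n}$. The kernels and cokernels of its two
projections have smaller support. Hence $\cO_V\in\cT$.

The exterior product is fully faithful by the K\"unneth formula
\cite[Proposition 6.20]{Lu1}. Its image generates, by the first
assertion applied to $\pi\times\pi$.
\end{proof}

\subsection{Kernels supported over the diagonal}
We identify $K\in D(Y\times Y)$ with the endofunctor
$y\mapsto p_{1*}(K\otimes p_2^*y)$ of $D(Y)$. Let
$Z=Y\times_XY\subset Y\times Y$. Denote by $D_Z\subset D(Y\times Y)$
the subcategory of complexes with cohomology supported on $Z$, and by
$\cM\subset D_Z$ the subcategory of perfect ones. The category $D_Z$ is
compactly generated by $\cM$ \cite[Theorem 6.8]{Ro}.

The subset $Z$ is an equivalence relation which is proper over both
factors, and $Y$ is smooth. Hence $\cM$ contains the identity and is
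closed under composition, and each $m\in\cM$ preserves $\cP$. By
Grothendieck duality $m$ has left and right adjoints $m^L,m^R\in\cM$.
Their kernels are the transposed dual of $m$, twisted by the dualizing
complex of one of the factors. The category $D_Z$ is stable under
composition with $\cM$ on either side.

\begin{defi}
A {\it $Y$-object} of a category $\cT$ is a functor $a:\cP\to\cT$. For
a set $S$ of $Y$-objects, $\langle S\rangle$ is the smallest strictly
full triangulated subcategory of $\Fun(\cP,\cT)$ which contains all the
compositions $sm$ with $s\in S$, $m\in\cM$. We do not add direct
summands.
\end{defi}

By (F2), $Y$-objects are compact among the continuous functors
$D(Y)\to D(\cT)$. For a $Y$-object $a$ and any continuous functor
$b:D(Y)\to D(\cT)$ put
$$[a,b]=a^Rb\in D(Y\times Y),$$
where $a^R$ is the right adjoint of $a$. Thus
$\Hom(x,[a,b]y)=\Hom(ax,by)$. This construction is exact in both
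variables and commutes with colimits in $b$. For $m,m'\in\cM$ we have
\begin{equation}\label{bracket}
\Hom(am,b)=\Hom(m,[a,b]),\qquad [am,bm']=m^R[a,b]m'.
\end{equation}
The basic example of a $Y$-object is $\pi_*:\cP\to\cD$.

\begin{lemma}\label{support}
If $a,b\in\langle\pi_*\rangle$, then $[a,b]\in D_Z$.
\end{lemma}

\begin{proof}
By \eqref{bracket} we may assume $a=b=\pi_*$. Let
$f=\pi\times\id:Y\times Y\to X\times Y$, and let $\gamma:Y\to X\times Y$
be the graph of $\pi$. For $x,y\in\cP$ there are natural isomorphisms
\begin{align*}
\Hom(x\boxtimes y^\vee,f^!\gamma_*\cO_Y)
&=\Hom(\pi_*x\boxtimes y^\vee,\gamma_*\cO_Y)\\
&=\Hom(\pi^*\pi_*x,y)=\Hom(\pi_*x,\pi_*y).
\end{align*}
So $[\pi_*,\pi_*]=f^!\gamma_*\cO_Y$. As $f$ is proper, $f^!$ commutes,
on bounded below complexes, with restriction to open subsets of
$X\times Y$. Hence this kernel is supported on $f^{-1}(\gamma(Y))=Z$.
\end{proof}

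\subsection{Towers and their quotients}

\begin{defi}
A {\it tower} is a category $\cC$ with a family of $Y$-objects $c_i$,
indexed by a totally ordered set, such that

1) each $c_i$ is an embedding, and their images generate $\cC$;

2) $[c_i,c_j]=0$ for $i<j$, and $[c_i,c_j]\in\cM$ for $i>j$.

\noindent The objects of $\langle\{c_i\}\rangle$ are called
{\it cellular}. The tower is {\it finite} if the family is finite.
\end{defi}

By \eqref{bracket}, $[a,b]\in\cM$ for all cellular $a,b$. The category
$\cP$ with its identity functor is a tower. Let $F:\cC'\to\cC$ be a
functor between towers such that all $Fc'_i$ are cellular. Then
$\Cyl(F)$ is a tower, with the $c'_i$ placed after the $c_j$, because
$[c'_i,c_j]=[Fc'_i,c_j]$.

For a set $S$ of cellular $Y$-objects, $\cC/S$ denotes the quotient of
$\cC$ by all the objects $sy$ with $s\in S$, $y\in\cP$.

\begin{lemma}\label{lifting}
Let $q:\cC\to\cC/S$ be the quotient functor, and let $a,b$ be cellular.

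a) We have $[qa,qb]\in D_Z$.

b) Every morphism $qa\to qb$ has the form $q(g)q(s)^{-1}$, where
$a\xleftarrow{s}a'\xrightarrow{g}b$ are morphisms of cellular
$Y$-objects and $q(s)$ is invertible.

c) Every object of $\langle\{qc_i\}\rangle$ is isomorphic to the image
under $q$ of a cellular $Y$-object.
\end{lemma}

\begin{proof}
We work in the category of continuous functors $D(Y)\to D(\cC)$. Let
$b'$ be the colimit of $t$ over the filtered category of all morphisms
$t\to b$ with $t\in\langle S\rangle$, and put $b''=\Cone(b'\to b)$.
Then $b''$ is the filtered colimit of the cellular objects
$\Cone(t\to b)$. Hence $[c,b'']\in D_Z$ for every cellular $c$.

The objects of $\langle S\rangle$ are compact, so $\Hom(t,b'')=0$ for
all $t\in\langle S\rangle$. By \eqref{bracket}, $\Hom(m,[t,b''])=0$ for
all $m\in\cM$ and $t\in S$. Since $\cM$ generates $D_Z$, this gives
$[t,b'']=0$. Thus the values of $b''$ are right orthogonal to the
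kernel of $q$, while the values of $b'$ lie in this kernel. It follows
that $b''=q^Rqb$. Therefore
$$[qa,qb]=[a,b''],\qquad \Hom(qa,qb)=\Hom(a,b'').$$
The first equality proves a). Since $a$ is compact, a morphism
$a\to b''$ factors through some $b_1=\Cone(t\to b)$. The homotopy fibre
product $a'=a\times_{b_1}b$ is cellular, and the fibre of $a'\to a$ is
$t$. This proves b). By b), the images of cellular objects are closed
under cones up to isomorphism, which proves c).
\end{proof}

\section{Coherent sheaves as a quotient of a finite tower}\label{sec-quotient}

\subsection{Finite domination}

\begin{prop}\label{domination}
There exist a finite tower $\cC$ with $Y$-objects $c_0,\dots,c_n$, a
quotient $q:\cC\to\cT=\cC/S$ by cellular $Y$-objects, and functors
$$\cD\xrightarrow{\sigma}\cT\xrightarrow{\rho}\cD$$
with the following properties.

1) For $i\geq1$ the subcategory $\cC_{\leq i}$ generated by
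$c_0,\dots,c_i$ is the cylinder of a cellular $Y$-object $F_i$ of
$\cC_{\leq i-1}$.

2) $\rho qc_0\simeq\pi_*$, and $\rho qc_i\in\langle\pi_*\rangle$ for
all $i$.

3) $\rho\sigma\simeq\id$ and $\sigma\pi_*\simeq qc_0$.
\end{prop}

\begin{proof}
We first present $\cD$ as a quotient of an infinite tower, and then
pass to a finite part of it.

\smallskip
\noindent{\bf Step 1.}
Consider towers $\cC$ equipped with a functor $r:\cC\to\cD$ such that
all $rc_i$ lie in $\langle\pi_*\rangle$. Suppose we are given cellular
$Y$-objects $a,b$ and a morphism $\varphi:ra\to rb$. The tower
$\Cyl(a\oplus b)$ contains $\cC$ and has one new $Y$-object $c$, with a
morphism $c\to a\oplus b$. By \eqref{triple} we can extend $r$ to it so
that $rc=ra$ and this morphism goes to $(\id,\varphi)$.

Start with the tower $\cP$ and $r=\pi_*$. Well-order the triples
$(a,b,\varphi)$ and perform the above operation for each of them,
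taking unions at limit steps. Do the same with the resulting tower, and
so on, countably many times. The union is a tower $\cC_\infty$ with a
well-ordered family $\{c_\alpha\}$ and a functor $r:\cC_\infty\to\cD$.
Any two of its cellular $Y$-objects $a,b$ appear after finitely many
rounds. Hence every morphism $ra\to rb$ has the form $r(g)r(s)^{-1}$,
where $a\xleftarrow{s}c\xrightarrow{g}b$, the object $c$ is cellular,
and $r(s)$ is invertible.

\smallskip
\noindent{\bf Step 2.}
Let $S_\infty$ consist of all cellular $Y$-objects killed by $r$, and
let $q_\infty$ be the quotient functor. We claim that the induced
functor $\cC_\infty/S_\infty\to\cD$ is an equivalence.

By Lemma \ref{lifting} c), the objects $q_\infty a$ with $a$ cellular
form a triangulated category $\cQ$. The functor $\cQ\to\Fun(\cP,\cD)$
is full by Step 1, and it kills no nonzero object. Such a functor is
faithful, by an argument of Rickard \cite{Ri}. Namely, suppose that it
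kills $f:u\to v$, and let $g:v\to\Cone(f)$ be the natural morphism. The
image of $g$ has a left inverse, which by fullness is the image of some
$h$. The cone of $hg$ is killed, so $hg$ is invertible. Since $gf=0$,
we get $f=0$.

By \eqref{bracket}, the natural morphism
$$[q_\infty c_\alpha,q_\infty c_\beta]\to[rc_\alpha,rc_\beta]$$
therefore becomes an isomorphism after applying $\Hom(m,-)$ for any
$m\in\cM$. Both kernels lie in $D_Z$, by Lemmas \ref{lifting} a) and
\ref{support}. So this morphism is an isomorphism. Thus our functor is
fully faithful on generators. Its image generates $\cD$ by Lemma
\ref{devissage}, and the claim follows.

\smallskip
\noindent{\bf Step 3.}
For $\alpha>0$ the $Y$-object $c_\alpha$ was added by forming the
cylinder of a cellular object $F_\alpha$, which is built from finitely
many earlier $c_\beta$. Call a finite set of indices $I\ni0$
{\it closed} if
$F_\alpha\in\langle\{c_\beta:\beta\in I,\ \beta<\alpha\}\rangle$ for
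all nonzero $\alpha\in I$. By transfinite induction every finite set of
indices lies in a closed one. For closed $I$, the full subcategory
$\cC_I$ generated by the $c_\alpha$, $\alpha\in I$, is a finite tower
satisfying 1).

By Step 2, $\cD$ is the filtered colimit of the categories $\cC_I/S$,
where $I$ is closed and $S\subset S_\infty$ is a finite set of cellular
$Y$-objects of $\cC_I$. The functors $\rho:\cC_I/S\to\cD$ satisfy 2).
By Corollary \ref{hfp} in the appendix, the identity of $\cD$ factors
through a functor $\sigma:\cD\to\cC_I/S$ for some pair $(I,S)$. The
$Y$-objects $\sigma\pi_*$ and $qc_0$ become isomorphic in the colimit.
By (F2) and (F3) they become isomorphic after enlarging $(I,S)$.
\end{proof}

\subsection{The mapping torus}
Put $\cD'=\cD\otimes\Perf(\bbG_m)$.

\begin{prop}\label{torus}
There exist a finite tower $\cC$, which is a glued category with all
components equal to $Y$, and a quotient functor $q:\cC\to\cD'$ such
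that $qc_i\simeq a_i\boxtimes\cO_{\bbG_m}$ with
$a_i\in\langle\pi_*\rangle$ and $a_0=\pi_*$.
\end{prop}

\begin{proof}
In this proof $\cC,q,S,\cT,\sigma,\rho$ are as in Proposition
\ref{domination}, and the required tower is denoted by $\cC'$. Put
$e=\sigma\rho:\cT\to\cT$.

We first construct a functor $\tilde e:\cC\to\cC$ such that
$q\tilde e\simeq eq$ and all $\tilde ec_i$ are cellular. By 2) and 3)
we have $eqc_i\in\langle\sigma\pi_*\rangle=\langle qc_0\rangle$. So
$eqc_i$ lifts to a cellular $Y$-object, by Lemma \ref{lifting} c). This
defines $\tilde e$ on $\cC_{\leq0}$. Suppose that $\tilde e$ is defined
on $\cC_{\leq i-1}$. Then $\tilde eF_i$ is cellular. In terms of
\eqref{triple}, the restriction of $eq$ to $\cC_{\leq i}=\Cyl(F_i)$ is
determined by its restriction to $\cC_{\leq i-1}$ and by the morphism
$$eqc_i\to eqF_i\simeq q\tilde eF_i.$$
By Lemma \ref{lifting} b), c) there are a cellular $a$, a morphism
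$g:a\to\tilde eF_i$ and an isomorphism $qa\simeq eqc_i$ which
identifies this morphism with $q(g)$. The triple $(a,\tilde e,g)$
extends $\tilde e$ to $\cC_{\leq i}$ as required.

Let $\cC'=\Cyl(\id\oplus\tilde e:\cC\to\cC)$. It is a finite tower, and
it is glued with components $Y$ by 1) and (F2). It comes with two
embeddings $j_1,j_2:\cC\to\cC'$ and with morphisms $j_1\to j_2$ and
$j_1\to j_2\tilde e$. Let $\cT'$ be the quotient of $\cC'$ by the
values of the cones of these two morphisms and by $j_2S$.

By \eqref{triple} and (F4), a functor $\cT'\to\cW$ is a functor
$g:\cT\to\cW$ with an isomorphism $gq\simeq gq\tilde e$. Since
$q\tilde e\simeq eq$, such an isomorphism amounts to an isomorphism
$g\simeq g\sigma\rho$. Now consider the data
$$g:\cT\to\cW,\qquad h:\cD\to\cW,\qquad h\simeq g\sigma,\qquad
g\simeq h\rho.$$
Eliminating $h$, we obtain a pair $(g,\ g\simeq g\sigma\rho)$.
Eliminating $g$, we obtain a pair $(h,\ h\simeq h\rho\sigma)$. As
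$\rho\sigma\simeq\id$, the latter is a functor $\cD\to\cW$ with an
automorphism, that is, a functor
$\cD\otimes\Perf(k[x,x^{-1}])\to\cW$. Hence $\cT'\simeq\cD'$. Under
this equivalence both $j_1c_i$ and $j_2c_i$ go to
$\rho qc_i\boxtimes\cO_{\bbG_m}$, and it remains to apply 2).
\end{proof}

\section{Construction of the resolution}\label{sec-resolution}

Fix $q:\cC\to\cD'$ as in Proposition \ref{torus}. Let $\kappa$ be the
skyscraper sheaf at $1\in\bbG_m$, and let $\Lambda\subset\Perf(\bbG_m)$
be the subcategory which it generates.

\begin{lemma}\label{lift-perf}
There is an embedding $\iota:\Perf(X)\otimes\Lambda\to\cC$ with a
natural isomorphism $\Hom(\iota\beta,v)\simeq\Hom(\beta,qv)$ for
$\beta\in\Perf(X)\otimes\Lambda$ and $v\in\cC$.
\end{lemma}

\begin{proof}
Let $b\in\Perf(X)$. We claim that the covariant module
$M(v)=\Hom(b\boxtimes\kappa,qv)$ is corepresentable.

Call a covariant $\cC$-module {\it good} if its restriction along each
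$c_i$ is corepresentable on $\cP$. Good modules are closed under shifts
and cones. The module $\Hom(c_jx,-)$ is good for $x\in\cP$, since its
restriction along $c_i$ is corepresented by $[c_j,c_i]^Lx$. The module
$M$ is good as well. Indeed, $M(c_iy)=\Hom(b,a_iy)[-1]$ with
$a_i\in\langle\pi_*\rangle$, and
$\Hom(b,\pi_*my)=\Hom(m^L\pi^*b,y)$ for $m\in\cM$.

Let $M'$ be a good module which vanishes on the image of $c_j$ for all
$j>i$, and write $M'c_i=\Hom(x,-)$. The cone of the Yoneda morphism
$\Hom(c_ix,-)\to M'$ is good and vanishes on the image of $c_j$ for all
$j\geq i$. After finitely many such steps we reach the zero module. So
every good module is corepresentable, which proves the claim.

Let $\cC^\flat\subset\cC$ be the left orthogonal of $\Ker q$. For
$u\in\cC^\flat$ and $v\in\cC$ we have $\Hom(u,v)=\Hom(qu,qv)$. In
particular $q$ embeds $\cC^\flat$ in $\cD'$ as a thick subcategory. If
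$u$ corepresents $M$, then $u\in\cC^\flat$, and the universal morphism
$b\boxtimes\kappa\to qu$ induces an isomorphism on $\Hom(-,qv)$ for all
$v$. So it is an isomorphism. Thus $q(\cC^\flat)$ contains
$\Perf(X)\otimes\Lambda$, and we take for $\iota$ the inverse of $q$.
\end{proof}

\subsection{An exceptional object}
Let $\fm$ be the ideal sheaf of the point $(1,1)\in\bbG_m^2$. Consider
the gluing $\Lambda\ltimes_{N_0}\Lambda^{\op}$ along the bimodule
$$N_0(\lambda,\lambda')=\Hom(\lambda\boxtimes\lambda',\fm[1]).$$

\begin{lemma}\label{exceptional}
The category $\Lambda\ltimes_{N_0}\Lambda^{\op}$ contains an object $E$
with $\End(E)\simeq k$.
\end{lemma}

\begin{proof}
Consider the exact triangle
$\cO\to\kappa\boxtimes\kappa\xrightarrow{\mu}\fm[1]$ on $\bbG_m^2$. The
algebra $\Ext^\bullet(\kappa\boxtimes\kappa,\kappa\boxtimes\kappa)$ has
the basis $1,\delta_1,\delta_2,\delta_1\delta_2$, where $\delta_i$ has
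degree one and comes from the $i$-th factor. The space
$\Ext^\bullet(\kappa\boxtimes\kappa,\cO)$ is one-dimensional and lies
in degree two. It maps onto $k\delta_1\delta_2$, since
$\Ext^3(\kappa\boxtimes\kappa,\fm)=0$. So the cohomology of
$N_0(\kappa,\kappa)$ has the basis $\mu,\mu\delta_1,\mu\delta_2$.

In the gluing, $\mu$ is a morphism from $\kappa\in\Lambda$ to
$\kappa\in\Lambda^{\op}$. Let $E$ be its cone. Then $\End(E)$ is the
fibre of the map
$$\End(\kappa)\oplus\End(\kappa)\to N_0(\kappa,\kappa),\qquad
(f,g)\mapsto\mu(f\boxtimes1)-\mu(1\boxtimes g).$$
On cohomology this map is surjective, and its kernel is spanned by
$(1,1)$.
\end{proof}

\subsection{The gluing bimodule}
By Lemma \ref{devissage} the category $\cD'\otimes\cD'$ is
$D^b(\coh(X\times X))\otimes\Perf(\bbG_m^2)$. It contains the object
$$K=\cO_\Delta\boxtimes\fm[1],$$
where $\Delta\subset X\times X$ is the diagonal. Put $q_2=q\otimes q$.
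This is a quotient functor by (F3).

\begin{lemma}\label{embedding}
Let $\tilde K\in D(\cC\otimes\cC)$ satisfy $q_2\tilde K\simeq K$, and
put $N(u,v)=\Hom(u\boxtimes v,\tilde K)$. Then $\Perf(X)$ embeds in
$\cC\ltimes_N\cC^{\op}$.
\end{lemma}

\begin{proof}
For $\beta,\beta'\in\Perf(X)\otimes\Lambda$ and
$L\in D(\cC\otimes\cC)$, the functor $q_2$ induces an isomorphism
$$\Hom(\iota\beta\boxtimes\iota\beta',L)\simeq
\Hom(\beta\boxtimes\beta',q_2L).$$
Indeed, this holds for $L=u\boxtimes v$ by Lemma \ref{lift-perf}, and
both sides commute with colimits in $L$. Hence
$$N(\iota(b\boxtimes\lambda),\iota(b'\boxtimes\lambda'))\simeq
\Hom_X(b,b'^{\vee})\otimes N_0(\lambda,\lambda')$$
as bimodules. Under the duality $\Perf(X)^{\op}=\Perf(X)$ the first
factor is the diagonal bimodule. So $\cC\ltimes_N\cC^{\op}$ contains
$\Perf(X)\otimes(\Lambda\ltimes_{N_0}\Lambda^{\op})$ as a full
subcategory. By Lemma \ref{exceptional} the functor
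$b\mapsto b\boxtimes E$ embeds $\Perf(X)$ in it.
\end{proof}

We construct $\tilde K$ as a telescope. By (F4) there is an object
$L\in\cC\otimes\cC$ with $q_2L\simeq K\oplus K[1]$. Write the projector
$\epsilon$ onto $K$ as a fraction $q_2(g)q_2(s)^{-1}$, where
$s,g:L'\to L$ are morphisms in $\cC\otimes\cC$. Let $z$ be the
coordinate on $\bbA^1$, and put
\begin{equation}\label{Lhat}
\hat L=\Cone\bigl(s-zg:L'\boxtimes\cO\to L\boxtimes\cO\bigr)\in
\cC\otimes\cC\otimes\Perf(\bbA^1).
\end{equation}
Let $\tilde K=\Cone(s-zg:L'\otimes k[z]\to L\otimes k[z])$ be its
direct image in $D(\cC\otimes\cC)$. Then $q_2\tilde K$ is the cone of
the endomorphism $1-z\epsilon$ of $(K\oplus K[1])\otimes k[z]$. This
endomorphism is $1-z$ on the first summand and the identity on the
second. Hence $q_2\tilde K\simeq K$. So Lemma \ref{embedding} applies
to the bimodule
\begin{equation}\label{bimodule}
N(u,v)=\Hom(u\boxtimes v\boxtimes\cO_{\bbA^1},\hat L).
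\end{equation}

\begin{theo}\label{th-main}
Let $\pi:Y\to X$ be proper and surjective, with $Y$ smooth. Then
$\Perf(X)$ embeds in a glued category $\cG$ each of whose components is
$Y$ or $Y\times\bbA^1$. If $A$ is the endomorphism DG algebra of a
generator of $\cG$, then $A$ is smooth with bounded cohomology, and
$D(X)\to D(A)$ is a categorical resolution.
\end{theo}

\begin{proof}
Let $\cG_1=\cC\ltimes_{N_1}(\cC\otimes\Perf(\bbA^1))^{\op}$, where
$N_1(u,w)=\Hom(u\boxtimes w,\hat L)$. This bimodule is perfect, so
$\cG_1$ is glued. Next let $\cG=\cG_1\ltimes_{N_2}\cC^{\op}$, where
$$N_2(w,v)=\Hom_{\cG_1}(w,v\boxtimes\cO_{\bbA^1}).$$
This is the bimodule of a functor $\cC^{\op}\to\cG_1$, so it is perfect
by (F2). Thus $\cG$ is glued and has the required components. The
restriction of $N_2$ to $\cC\subset\cG_1$ is the bimodule
\eqref{bimodule}. Hence
$\Perf(X)\subset\cC\ltimes_N\cC^{\op}\subset\cG$.
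\end{proof}

\begin{remark}\label{proper}
Suppose that the class of $\cO_X$ in $K_0(\cD)$ lies in $\pi_*K_0(Y)$.
Then the class of $\cO_\Delta$ lies in $(\pi\times\pi)_*K_0(Y\times Y)$.
Since $[\fm]=[\cO]$ and $a_0=\pi_*$, the class of $K$ comes from
$K_0(\cC\otimes\cC)$. By Thomason's theorem \cite{Th} we may then take
$\tilde K$ in $\cC\otimes\cC$. The category $\cC\ltimes_N\cC^{\op}$ of
Lemma \ref{embedding} is now glued with all components equal to $Y$, so
it is proper when $X$ is. In characteristic zero Hironaka's theorem
provides such a $\pi$, and we recover the existence of proper
resolutions proved in \cite{KL}. We do not know how to find such a
$\pi$ in characteristic $p$ without resolution of singularities.
\end{remark}

\part{Resolutions by algebras, varieties and poset schemes}

\section{Resolutions by ordinary algebras}

We begin with two reductions.

\begin{lemma}\label{reduction}
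Consider a class of categories such that the gluing of any two members
along a perfect bimodule embeds in a member. Let $\cG$ be a glued
category such that $\Perf(Y_i)$ embeds in a member for each component
$Y_i$. Then $\cG$ embeds in a member.
\end{lemma}

\begin{proof}
A perfect bimodule over two full subcategories is the restriction of a
perfect bimodule over the ambient categories, namely of the induced
one. Now use induction on the number of components.
\end{proof}

\begin{lemma}\label{cech}
Every glued category embeds in a glued category with affine components.
\end{lemma}

\begin{proof}
By Lemma \ref{reduction} it is enough to treat $\Perf(Y)$ with $Y$
smooth. The intersections of the members of a finite affine open cover
of $Y$ form a smooth poset scheme $\cU$ over $Y$. The direct image of
$\cO_\cU$ is the \v Cech resolution of $\cO_Y$. So
$\Perf(Y)\to\Perf(\cU)$ is an embedding \cite[Proposition 7.2]{Lu2}.
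The proof of \cite[Theorem 5.1]{Lu2} shows that $\Perf(\cU)$ is glued,
with these intersections as components.
\end{proof}

\begin{theo}\label{th-algebra}
For every scheme $X$ there is an embedding $\Perf(X)\to\Perf(A)$, where
$A$ is a smooth algebra concentrated in degree zero.
\end{theo}

\begin{proof}
By Theorem \ref{th-main} and the two lemmas, it is enough to embed
$\Perf(A_1)\ltimes_N\Perf(A_2)$ in such a category, where $A_1,A_2$ are
smooth algebras in degree zero and $N$ is a perfect bimodule. After a
shift, $N$ is a complex $N^0\to\dots\to N^\ell$ of finitely generated
projective bimodules.

Let $Q$ be the finite-dimensional algebra whose modules are the
complexes of vector spaces $V^0\to\dots\to V^\ell$. It is glued from
copies of $k$, so it is smooth. Let $P_j$ be the projective module with
$\Hom(P_j,V)=V^j$, and let $S_j$ be its simple quotient. The resolution
$P_\ell\to\dots\to P_0$ of $S_0$ shows that $\bR\Hom_Q(S_0,V)$ is $V$,
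regarded as a complex. In particular $\bR\Hom_Q(S_0,S_0)=k$, so
$u\mapsto u\boxtimes S_0$ embeds $\Perf(A_1)$ in $\Perf(A_1\otimes Q)$.

The complex $N$ defines an ordinary bimodule $\hat N$ over
$A_1\otimes Q$ and $A_2$. It is perfect, because it has a finite
filtration with quotients $N^j\otimes S_j$. By the above,
$\hat N(u\boxtimes S_0,v)=N(u,v)$. So our gluing embeds in
$\Perf(A_1\otimes Q)\ltimes_{\hat N}\Perf(A_2)=\Perf(A)$, where
$$A=\begin{pmatrix}A_1\otimes Q&0\\ \hat N&A_2\end{pmatrix}$$
is smooth and concentrated in degree zero.
\end{proof}

\section{Resolutions by smooth varieties}

Orlov \cite{Or} proved that a gluing of smooth projective varieties
embeds in the derived category of a smooth projective variety. We adapt
his method to the quasi-projective case.

\begin{defi}
A variety $W$ is {\it acyclic} if it is smooth, quasi-projective and
rational, and $\bR\Gamma(W,\cO_W)=k$.
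\end{defi}

Acyclic varieties are closed under products, projective bundles and
blowups with smooth centres. If $W$ is acyclic, the inverse image along
any projection $M\times W\to M$ is an embedding.

\begin{lemma}\label{bundle}
Let $M$ be a smooth quasi-projective variety and $K\in\Perf(M)$. There
exist a projective bundle $W$ over some $M\times\bbP^n$, a line bundle
$\cL$ on $W$ and an integer $t$ such that the projection $p:W\to M$
satisfies
$$p_*\cO_W=\cO_M,\qquad p_*\cL[t]\simeq K,\qquad p_*\cL^{-1}=0.$$
\end{lemma}

\begin{proof}
After a shift, $K$ is a complex of vector bundles in degrees
$0,\dots,n$ with $n\geq1$. Let $\cK$ be the exact Koszul complex on
$\bbP^n$, with $\cK^0=\cO$ and $\cK^{-i}$ a sum of copies of $\cO(-i)$.
The total complex of $K\boxtimes\cK$ is a bounded exact complex of
vector bundles. So its subcomplex of terms of degree $\geq0$ is
quasi-isomorphic to a vector bundle $F$. This subcomplex contains
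$K\boxtimes\cO$, and the quotient consists of the terms
$K^j\boxtimes\cK^{-i}$ with $1\leq i\leq j\leq n$. These terms have
zero direct image on $M$. Hence the direct image of $F$ is $K$. Adding
copies of $\cO(-1)$, we may assume that $F$ has rank at least two. Take
for $W$ the bundle of rank one quotients of $F$, and for $\cL$ the
tautological quotient.
\end{proof}

\begin{lemma}\label{glue-varieties}
Let $W_1,W_2$ be acyclic and let $N$ be a perfect bimodule. Then
$\Perf(W_1)\ltimes_N\Perf(W_2)$ embeds in $\Perf(W)$ for an acyclic
$W$, which is projective if $W_1$ and $W_2$ are.
\end{lemma}

\begin{proof}
Write $N(u,v)=\bR\Gamma(W_1\times W_2,(u^\vee\boxtimes v)\otimes K)$
with $K$ perfect, and apply Lemma \ref{bundle} to $K$. The functors
$$\Phi_1u=p^*p_1^*u,\qquad \Phi_2v=p^*p_2^*v\otimes\cL[t]$$
are embeddings. The projection formula gives
$\Hom(\Phi_1u,\Phi_2v)=N(u,v)$ and $\Hom(\Phi_2v,\Phi_1u)=0$.
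\end{proof}

To handle affine components we use a classical surface.

\begin{lemma}\label{surface}
If $k$ is not algebraic over a finite field, there is an acyclic
surface $V$ which contains $\bbA^1$ as a closed subvariety.
\end{lemma}

\begin{proof}
Let $C\subset\bbP^2$ be the nodal cubic $xyz=x^3+y^3$. Its smooth
$k$-points form a torsor under $\Pic^0(C)=k^\times$. By assumption this
group has infinitely many elements of infinite order. So we can choose
distinct smooth $k$-points $x_1,\dots,x_9$ such that
$\xi=\cO_C(3)(-\sum x_i)$ has infinite order. Let $\bar V$ be the
blowup of these points and $\tilde C\simeq C$ the strict transform. Put
$V=\bar V\setminus\tilde C$.

We have $\cO(n\tilde C)|_{\tilde C}=\xi^n$. For $n\geq1$ this is a
nontrivial line bundle of degree zero on an integral curve of
arithmetic genus one, so it has no cohomology. Therefore
$$\bR\Gamma(V,\cO)=\varinjlim\bR\Gamma(\bar V,\cO(n\tilde C))
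=\bR\Gamma(\bar V,\cO)=k.$$
Each exceptional curve meets $V$ in a closed affine line.
\end{proof}

\begin{prop}\label{realization}
Let $\cG$ be a glued category.

a) If its components are projective, then $\cG$ embeds in $\Perf(W)$
for a projective acyclic $W$.

b) If $k$ is not algebraic over a finite field, then $\cG$ embeds in
$\Perf(W)$ for an acyclic $W$.
\end{prop}

\begin{proof}
By Lemmas \ref{reduction}, \ref{cech} and \ref{glue-varieties} we may
assume that $\cG=\Perf(Y)$, where $Y$ is smooth and connected, and is
projective in case a) and affine in case b). Realize $Y$ as a closed
subvariety of codimension at least two in $\bbP^n$ in case a), and in
$V^n\supset\bbA^n$ in case b). Let $W$ be the blowup along $Y$. It is
acyclic.

Let $j:H\to W$ be the exceptional divisor and $f:H\to Y$ the
projection. For $F\in\Perf(H)$ the cone of $j^*j_*F\to F$ is
$F\otimes\cO_H(1)[2]$. Moreover $f_*\cO_H=\cO_Y$ and $f_*\cO_H(-1)=0$.
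Hence $j_*f^*:\Perf(Y)\to\Perf(W)$ is an embedding.
\end{proof}

Combining part b) with Theorem \ref{th-main} we obtain the following.

\begin{theo}\label{th-variety}
Assume that $k$ is not algebraic over a finite field. Then for every
scheme $X$ there is an embedding $\Perf(X)\to\Perf(W)$, where $W$ is a
smooth quasi-projective rational variety. \qed
\end{theo}

\section{Resolutions by poset schemes}

The next theorem holds over every perfect field, finite fields
included. We use the notation of \cite{Lu2} for poset schemes.

\begin{theo}\label{th-poset}
Let $X$ be a proper scheme. There exist a smooth projective variety
$W$, an open subset $U\subset W$ and an embedding
$\Perf(X)\to\Perf(\cX)$, where $\cX$ is the poset scheme
$W\hookleftarrow U\hookrightarrow W$.
\end{theo}

The category $\Perf(\cX)$ is smooth by \cite[Theorem 5.1]{Lu2}, so this
is a categorical resolution.

\begin{proof}
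Choose $Y$ projective and keep the notation of Section
\ref{sec-resolution}. By Proposition \ref{realization} a) we may regard
$\cC$ as a full subcategory of $\Perf(W_0)$, with $W_0$ projective and
acyclic. The object \eqref{Lhat} extends to the perfect complex
$$\bar L=\Cone\bigl(z_0s-z_1g:L'\boxtimes\cO(-1)\to L\boxtimes\cO\bigr)$$
on $M=W_0\times W_0\times\bbP^1$. Apply Lemma \ref{bundle} to $\bar L$,
and let $U\subset W$ be the preimage of $\bbA^1$. The formulas
$$\Phi_1u=p^*p_1^*u,\qquad \Phi_2v=p^*p_2^*v^\vee\otimes\cL[t]$$
define embeddings of $\cC$ and $\cC^{\op}$ in $\Perf(W)$. By the
projection formula, the bimodule \eqref{bimodule} is
$N(u,v)=\Hom_U(\Phi_1u,\Phi_2v)$.

Index the two copies of $W$ in $\cX$ by $1,2$, and $U$ by $0$. Recall
that the restriction $G\mapsto G_\alpha$ has a left adjoint
$j_{\alpha+}$. Define functors $\Psi_1,\Psi_2:\Perf(W)\to\Perf(\cX)$ by
$$\Psi_1F=\Cone\bigl(j_{0+}(F|_U)\to j_{1+}F\bigr),\qquad
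\Psi_2F=j_{2+}F.$$
The components of $\Psi_1F$ at $1,2,0$ are $F,0,0$, and those of
$\Psi_2F$ are $0,F,F|_U$. By adjunction,
$\Hom(\Psi_2F,G)=\Hom_W(F,G_2)$, and $\Hom(\Psi_1F,G)$ is the fibre of
$\Hom_W(F,G_1)\to\Hom_U(F,G_0)$. So both functors are embeddings, and
$$\Hom(\Psi_2F',\Psi_1F)=0,\qquad
\Hom(\Psi_1F,\Psi_2F')=\Hom_U(F,F')[-1].$$
Hence the images of $\Psi_1\Phi_1$ and $\Psi_2\Phi_2$ generate a copy
of $\cC\ltimes_N\cC^{\op}$. It contains $\Perf(X)$ by Lemma
\ref{embedding}.
\end{proof}

\section{Imperfect fields}\label{sec-imperfect}

\begin{prop}\label{imperfect}
Let $k$ be an imperfect field of characteristic $p$, and let
$F=k(a^{1/p})$ with $a\notin k^p$. Then the $k$-scheme $\Spec F$ has no
categorical resolution.
\end{prop}

\begin{proof}
A resolution would consist of a smooth DG algebra $A$ and a DG
$F\otimes A$-module $M$ such that $F\to\bR\Hom_A(M,M)$ is a
quasi-isomorphism. Put $R=F\otimes F\simeq F[x]/x^p$. Since $A$ is
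smooth, the object
$$F\simeq\bR\Hom_{A^{\op}\otimes A}(A,\Hom_k(M,M))$$
lies in the thick subcategory of $D(R)$ generated by $\Hom_k(M,M)$. As
a complex over $F$, the module $M$ is homotopy equivalent to a sum of
shifts of $F$. So $\Hom_k(M,M)$ is isomorphic in $D(R)$ to a complex of
injective modules with zero differential. Consequently any class
$\eta\in\Ext^2_R(F,F)$ acts by zero on $\Ext_R^\bullet(F,\Hom_k(M,M))$.
It therefore acts nilpotently on $\Ext_R^\bullet(F,J)$ for every $J$ in
that thick subcategory, in particular for $J=F$. But the periodicity
class in $\Ext_R^2(F,F)$ is not nilpotent.
\end{proof}

\part{Appendix}

\section{Smooth DG algebras and filtered colimits}

This section depends only on Subsection \ref{conventions} and Lemma
\ref{devissage}. The idea of working with operators modulo those of
finite rank comes from Efimov's paper \cite{Ef3}.

\begin{prop}\label{finiteness}
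Let $E$ be a smooth DG algebra such that each $H^i(E)$ is
finite-dimensional and $H^i(E)=0$ for $i\ll0$. Then every functor from
$\Perf(E)$ to a filtered colimit $\cT=\varinjlim\cT_\lambda$ factors
through some $\cT_\lambda$.
\end{prop}

\begin{proof}
{\bf Step 1.}
By (F2) and (F3) the functor is induced by a perfect bimodule
$K_0\in\Perf(E)^{\op}\otimes\cT_0$, for some index $0$. We must show
that, for some $\lambda$, the induced bimodule $K_\lambda$ is perfect
as a module over $\cT_\lambda$ alone. The object $K_0$ lies in the
subcategory generated by $E\boxtimes t$ for some $t\in\cT_0$. Replace
each $\cT_\lambda$ by the endomorphism DG algebra $A_\lambda$ of the
image of $t$. We may assume that the $A_\lambda$ form a strict directed
system with colimit $A$. We may also replace $E$ by $E^{\op}$ and $K_0$
by $K_0\oplus K_0[1]$. Then $K_0$ is a finitely generated semi-free
right $E\otimes A_0$-module:
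$$K_0=(V\otimes A_0,\ d+\delta).$$
Here $V$ is a finite direct sum of shifts of $E$, and
$\delta\in\End_E(V)\otimes A_0$ is strictly triangular. We know that
$K=K_0\otimes_{A_0}A$ is perfect over $A$. We need $\lambda$ such that
$K_\lambda=K_0\otimes_{A_0}A_\lambda$ is perfect over $A_\lambda$. Note
that $K$ and $K_\lambda$ are semi-free over $A$ and $A_\lambda$
respectively. In the rest of the proof $\Hom$ is not derived.

\smallskip
\noindent{\bf Step 2.}
For a complex of vector spaces $U$ and a DG algebra $B$, let $U\hot B$
be the complex whose elements of degree $n$ are the formal sums
$$\sum_{j\leq j_0}w_j,\qquad w_j\in U^j\otimes B^{n-j},$$
where $j_0$ depends on the element. We call $j$ the {\it weight} of
$w_j$. This is a DG functor of $U$, so it preserves homotopy
equivalences and cones. Every complex of vector spaces is homotopy
equivalent to its cohomology. So our assumptions on $E$ imply that the
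natural maps
\begin{equation}\label{completions}
E\otimes B\to E\hot B,\qquad E^*\hot B\to\Hom_k(E,B)
\end{equation}
are homotopy equivalences of $B$-bimodules. Since $\delta$ is
triangular, it follows that $K\to\hat K=(V\hot A,\ d+\delta)$ is a
homotopy equivalence of $A$-modules. The same holds for
$K_\lambda\to\hat K_\lambda$.

Put $R=\End_k(V)$. Then $R\hot A$ is a DG algebra which acts on
$V\hot A$ by $A$-linear operators. Consider the maps
$$I=V\otimes(V^*\hot A)\longrightarrow R\hot A\longrightarrow
H=\Hom_A(V\otimes A,V\hot A),$$
and give all three spaces the differential $\partial=d+[\delta,-]$. The
action of $E$ on $V$ commutes with $\delta$, so these are morphisms of
DG $E$-bimodules. By \eqref{completions} and the triangularity of
$\delta$, their composition is identified, up to quasi-isomorphism,
with the natural map
$$K\otimes_A\Hom_A(K,A)\to\Hom_A(K,K).$$
It is a quasi-isomorphism because $K$ is perfect over $A$.

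\smallskip
\noindent{\bf Step 3.}
Let $\Gamma=\bR\Hom_{E^{\op}\otimes E}(E,-)$. We claim that
$\Gamma(R\hot A)\to\Gamma(H)$ is a quasi-isomorphism. By triangularity
we may assume that $\delta=0$ and $V=E$. For any $E$-module $M$ we have
$\Gamma(\Hom_k(E,M))=\bR\Hom_E(E,M)=M$. So $\Gamma(H)=E\hot A$ and
$\Gamma(R)=E$. Since $E$ is a perfect bimodule, $\Gamma$ commutes with
$(-)\hot A$. Hence $\Gamma(R\hot A)=E\hot A$. Both identifications are
induced by the action of $E\hot A$ by left multiplication, and the
claim follows.

Consequently $\Gamma(I)\to\Gamma(R\hot A)$ is a quasi-isomorphism. The
unit of $R\hot A$ is a cocycle which commutes with $E$, so it defines a
morphism from the diagonal bimodule to $R\hot A$. In the derived
category this morphism lifts to $I$. Therefore
$$1=\phi+\partial h,\qquad \phi\in I,\quad h\in R\hot A.$$

\smallskip
\noindent{\bf Step 4.}
Discard from $\phi$ and $h$ all terms whose weight in $R\hot A$ is less
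than $-m$. We obtain elements $\phi'\in V\otimes V^*\otimes A$ and
$h'\in R\otimes A$. The differential $\partial$ raises weights by a
bounded amount. So for large $m$ the element
$$\nu=1-\phi'-\partial h'=(\phi-\phi')+\partial(h-h')$$
lies in $R^{<0}\otimes A$. Ordinary tensor products commute with
directed colimits. Hence, for some $\lambda$, the equation
$$\partial h'=1-\nu-\phi'$$
holds with $h'\in R\otimes A_\lambda$, $\nu\in R^{<0}\otimes A_\lambda$
and $\phi'\in V\otimes V^*\otimes A_\lambda$.

The geometric series inverts $1-\nu$ in $R\hot A_\lambda$. Let
$J\subset\End_{A_\lambda}(\hat K_\lambda)$ be the two-sided DG ideal of
operators whose image is contained in a finitely generated submodule.
Then $\phi'\in J$. Modulo $J$ the element $1-\nu$ is an invertible
coboundary. Its inverse is a cocycle, so $1$ is a coboundary modulo
$J$. Thus the identity of $\hat K_\lambda$ is homotopic to an element
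of $J$. By Step 2, the identity of $K_\lambda$ is homotopic to a
morphism whose image lies in a finitely generated submodule. As
$K_\lambda$ is semi-free, this image lies in a finitely generated
semi-free DG submodule. So $K_\lambda$ is a homotopy retract of that
submodule, and hence is perfect.
\end{proof}

\begin{cor}\label{hfp}
Let $X$ be a scheme. Every functor from $D^b(\coh X)$ to a filtered
colimit $\varinjlim\cT_\lambda$ factors through some $\cT_\lambda$.
\end{cor}

\begin{proof}
By Nagata's theorem $X$ is open in a proper scheme $\bar X$. By
\cite[Theorem 6.3]{Lu1} we have $D^b(\coh\bar X)=\Perf(E)$ for a smooth
DG algebra $E$, the endomorphism algebra of a bounded coherent complex.
Its cohomology is bounded below and, since $\bar X$ is proper,
finite-dimensional in each degree. The category $D^b(\coh X)$ is the
quotient of $D^b(\coh\bar X)$ by the complexes supported on
$\bar X\setminus X$. These are generated by a single object $G$, by
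Lemma \ref{devissage} applied to the reduced scheme
$\bar X\setminus X$. By Proposition \ref{finiteness} the induced
functor on $D^b(\coh\bar X)$ factors through some $\cT_\lambda$. After
increasing $\lambda$ this factorization kills $G$. By (F4) it then
descends to $D^b(\coh X)$.
\end{proof}

\end{document}
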